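\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\rr}{{\mathbb R}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\bo}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ga}{\alpha}
\newcommand{\gs}{\sigma}
\newcommand{\gt}{\tau}
\newcommand{\gl}{\lambda}
\newcommand{\gf}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\BTOP}{B\mathrm{TOP}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\id}{\operatorname{id}}

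\numberwithin{equation}{section}

\begin{document}

\title{When does an aspherical manifold bound an aspherical manifold?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hyperbolization procedures take a triangulation as their input. We prove that in dimensions $\ge 6$ every compact topological manifold, triangulable or not, can be hyperbolized relative to its boundary. It follows that a closed aspherical topological manifold of dimension $\neq 4$ which bounds is the boundary of an aspherical manifold. Outside of dimension $4$, this answers a question of Davis, Fowler and Lafont. It also follows that every closed topological manifold of dimension $\ge 6$ is cobordant to an aspherical manifold with word hyperbolic fundamental group, and that every compact aspherical manifold of dimension $\ge 6$ is a retract of a closed aspherical manifold of the same dimension.
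\smallskip

\noindent
\textbf{AMS classification numbers}. Primary: 57N70, 57Q15, 20F67\\
Secondary: 57R10, 57N55, 20F65
\end{abstract}

\section{Introduction}
At the end of \cite{dfl}, Davis, Fowler and Lafont ask, ``if an aspherical topological manifold $M$ bounds, does it bound an aspherical manifold?'' The difficulty is that the constructions which convert a given manifold into an aspherical one work simplex by simplex, while by Freedman \cite{freedman}, Casson, Galewski--Stern \cite{gs} and Manolescu \cite{man} there are nontriangulable manifolds in every dimension $\ge 4$. For the same reason one can ask whether every closed topological manifold is cobordant to an aspherical one. We will show that the first question has a positive answer when $\dim M\neq 4$, and the second in dimensions $\ge 6$.

In the presence of a triangulation, both questions are answered by Gromov's hyperbolization \cite{gromov}, as developed by Davis--Januszkiewicz and Davis--Januszkiewicz--Weinberger.

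\begin{theorem}\label{t:known}\textup{(\cite{dj}, \cite{djw}).}
A closed triangulable manifold is cobordant to one whose components are aspherical. A closed aspherical manifold which bounds a triangulable manifold bounds an aspherical manifold.
\end{theorem}

The conclusions have been sharpened many times. Charney and Davis \cite{cd} made the fundamental group word hyperbolic in the closed case, and Belegradek \cite{bel} proved relative hyperbolicity in the bounded case. Lafont and Ruffoni \cite{lr} made the hyperbolic groups virtually special. For smooth manifolds Ontaneda \cite{ont} obtained Riemannian metrics of negative curvature. Recently Bustamante, Reyes and Riolo \cite{brr} showed that the Charney--Davis procedure can be made to preserve stable tangent bundles. All of these results start from a triangulation or a cubulation. Beyond that setting, \cite{dfl} constructs particular nontriangulable aspherical manifolds and observes that those examples bound aspherically.

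Two definitions are needed to state our result. Manifolds are topological and may have boundary. We write $\gt_B:B\to\BTOP$ for the classifying map of the stable tangent microbundle of $B$. Suppose $B$ and $B'$ are compact $n$-manifolds with the same boundary. Say that $B'$ is \emph{normally cobordant to $B$} if there are a compact $(n+1)$-manifold $W$ with $\bo W=B\cup_{\bo B}B'$ and a retraction $r:W\to B$ with $\gt_W\simeq \gt_B\circ r$. We call $f=r\vert_{B'}$ the \emph{normal map}. It is the identity on the boundary, it has degree one, and $\gt_{B'}\simeq\gt_B\circ f$. An orientation, spin structure, or other stable tangential structure on $B$ pulls back to $W$ and to $B'$.

Next, let $(N,F)$ be a pair of compact ANRs, where $F$ may be empty. Call the pair \emph{hyperbolized} if for every compact ANR $A$ with aspherical components and every map $g:F\to A$, each component $Y$ of $A\cup_g N$ has the following three properties.
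\begin{enumerate}[\upshape (I)]
\item $Y$ is aspherical.
\item If $A_1,\dots,A_l$ are the components of $A$ which lie in $Y$, then each $\pi_1(A_j)\to\pi_1(Y)$ is injective.
\item $\pi_1(Y)$ is hyperbolic relative to $\pi_1(A_1),\dots,\pi_1(A_l)$.
\end{enumerate}
Relative hyperbolicity is meant in the sense of Bowditch \cite{bow}. Finite peripheral subgroups are disregarded, a group is hyperbolic relative to itself, and for $l=0$ condition (III) says that $\pi_1(Y)$ is word hyperbolic. Note that $F$ need not be aspherical and that $g$ need not be $\pi_1$-injective. Here is the main result.

\begin{theorem}\label{t:main}
Suppose $B$ is a compact, connected topological $n$-manifold, $n\ge 6$. Then there is a compact, connected manifold $B'$, normally cobordant to $B$, such that $(B',\bo B')$ is hyperbolized.
\end{theorem}

The applications come from different choices of $A$. The first answers the question in \cite{dfl}; it is new for $d\ge 5$.

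\begin{corollary}\label{c:bound}
Suppose $M$ is a closed topological manifold of dimension $d\geq 1$, $d\neq 4$, with aspherical components. If $M$ bounds a compact topological manifold, then it bounds a compact aspherical manifold $B'$. The components of $M$ are $\pi_1$-injective in $B'$, and $\pi_1(B')$ is hyperbolic relative to their fundamental groups. If $M$ is an oriented boundary, then $B'$ can be chosen to have $M$ as its oriented boundary.
\end{corollary}

\begin{corollary}\label{c:closed}
For every closed, connected topological manifold $M$ of dimension $\ge 6$, there is a closed aspherical manifold with word hyperbolic fundamental group which is normally cobordant to $M$.
\end{corollary}

There are cobordism classes which contain no triangulable manifold (Example~\ref{ex:gs}), so Corollary~\ref{c:closed} cannot be reduced to Theorem~\ref{t:known} by changing the representative. The last application is the conclusion of the reflection group trick \cite[Chapter 11]{dbook}, with no triangulation of the boundary.

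\begin{corollary}\label{c:reflect}
Every compact aspherical topological $n$-manifold $A$, $n\ge 6$, is a submanifold and a retract of a closed aspherical $n$-manifold whose fundamental group is hyperbolic relative to $\pi_1(A)$.
\end{corollary}

The plan of the proof resembles that of Davis's paper \cite{d14} on Coxeter orbifolds. He builds smooth structures and diffeomorphisms on a manifold with faces one face at a time. The obstructions die because they lie in the cohomology of a contractible space, and only the $4$-dimensional faces resist. We build a hyperbolization out of finitely many smooth manifolds with faces, one at a time. Each of them maps, by a normal map, into a single coordinate ball of $B$. Its smoothing obstructions are therefore pulled back from a contractible space. Once again the exception is a face of dimension $4$, and this accounts for the hypothesis $n\ge 6$.

The smooth structures used at successive stages have nothing to do with one another. One such change of structure already occurs in \cite{dfl}, where a particular hyperbolized boundary is given a new PL structure by Kirby--Siebenmann theory. To be able to repeat it we need the following observation (Proposition~\ref{p:patch}). The relative hyperbolization of a piece $P$ splits into two parts. One can be added to the region which is already aspherical. The other maps into the face along which $P$ meets the unfinished region. So the unfinished region gets more complicated at each stage, but its image in $B$ gets smaller.

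Sections~\ref{s:blocks} and \ref{s:pairs} put known constructions into the form we need, and Theorem~\ref{t:main} is proved in Section~\ref{s:exist}. The corollaries are deduced in Section~\ref{s:apps}. Section~\ref{s:low} extends Corollary~\ref{c:closed} to dimensions $2$ through $5$, apart from those $5$-manifolds for which $w_1\Delta\neq 0$, where $\Delta$ is the Kirby--Siebenmann class. We do not settle that case, nor the case of a nonsmoothable $4$-manifold in Corollary~\ref{c:bound}.

\section{Blocks}\label{s:blocks}
\paragraph{Manifolds with faces.}
Let $\Pi$ be the simplex $\gs^m$ or the cube $I^m$. A space $X$ is \emph{stratified over $\Pi$} if it is partitioned into \emph{strata} $X^\circ_\ga$, indexed by the nonempty faces $\ga$ of $\Pi$, so that each \emph{face} $X_\ga=\bigcup_{\beta\le\ga}X_\beta^\circ$ is closed. The strata of $\Pi$ are the relative interiors of its faces, and those of $X\times\rr^q$ are the sets $X_\ga^\circ\times \rr^q$. A map is \emph{strata-preserving} if it takes each stratum into the stratum with the same index.

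\begin{definition}\label{d:block}
A compact metrizable space $X$, stratified over $\Pi$, is a \emph{block over $\Pi$} if the following hold.
\begin{enumerate}[\upshape (B1)]
\item $X$ is covered by open sets which admit strata-preserving open embeddings in $\Pi$. (These embeddings are the \emph{charts}.)
\item Each face $X_\ga$ is nonempty and connected.
\item For some $q$ there is a strata-preserving local homeomorphism $X\times\rr^q\to\Pi\times\rr^q$.
\end{enumerate}
\end{definition}

Thus $X_\ga$ is a compact connected manifold of the same dimension as $\ga$. If $\ga$ is a vertex, $X_\ga$ is a single point.

A \emph{complex over $\Pi$} is a finite simplicial or cube complex $L$ with a \emph{folding} $\gf:L\to\Pi$, that is, a map which takes each cell isomorphically onto a face. For $X$ stratified over $\Pi$, form $X_L$ by taking a copy $X_c$ of $X_{\gf(c)}$ for each cell $c$ of $L$ and gluing along the inclusions $X_b\subset X_c$, $b\le c$. (This is the Williams functor of \cite[\S1]{dj}.) The space $X_L$ has strata indexed by the cells of $L$, a subcomplex $J$ gives a closed subspace $X_J$, and $\Pi_L=L$.

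\begin{lemma}\label{l:functor}
Let $X$ be a block and $L$ a complex over $\Pi$.
\begin{enumerate}[\upshape (1)]
\item $X_L$ is covered by open sets which admit strata-preserving open embeddings in $L$.
\item If $J$ is a connected subcomplex, then $X_J$ is connected.
\item There is a strata-preserving local homeomorphism $X_L\times\rr^q\to L\times\rr^q$.
\end{enumerate}
The open sets in \textup{(1)} can be taken invariant, and the maps in \textup{(1)} and \textup{(3)} equivariant, under all automorphisms of $L$ which preserve the folding.
\end{lemma}

\begin{proof}
A strata-preserving map $U\to U'$ induces an equivariant map $U_L\to U'_L$. If $U$ is open in $U'$, then $U_L$ is its inverse image under the natural map $U'_L\to U'$. Hence open embeddings induce open embeddings, and local homeomorphisms induce local homeomorphisms. So (1) and (3) follow from (B1) and (B3). Statement (2) is immediate from (B2).
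\end{proof}

\paragraph{Gromov's block.}
Suppose a block $G$ over $\gs^m$ is also a cube complex over $I^m$, in such a way that each $G_\ga$ is a subcomplex. The \emph{carrier} of a cube is the index of the stratum which contains its relative interior. Call $G$ \emph{cubical} if its vertex links are flag complexes and
\begin{itemize}
\item[($*$)] for each cube of positive dimension and each of its vertices $x$, some edge of the cube at $x$ has the same carrier as the cube.
\end{itemize}

\begin{lemma}\label{l:flag}
Let $G$ be a cubical block and $L$ a complex over $\gs^m$. Then $G_L$ is a cube complex over $I^m$ which satisfies \textup{($*$)} and has flag vertex links. For any subcomplex $J$, the link of a vertex in $G_J$ is a full subcomplex of its link in $G_L$.
\end{lemma}

\begin{proof}
The folding is $G_L\to G\to I^m$. Carriers are now simplices of $L$, and ($*$) is inherited from $G$. It says that the carrier of a cube is the largest of the carriers of its edges at $x$. This gives the last assertion. In particular, each $G_\ga$ has flag links. Suppose some edges of $G_L$ at $x$ pairwise span squares. By ($*$) their carriers form a chain, with largest element $c$, say. These edges, and all cubes spanned by subsets of them, lie in $G_c$. Since $G_c$ has flag links, the edges span exactly one cube.
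\end{proof}

The next construction is Gromov's (cf.~\cite[\S3.4]{gromov}, \cite[\S4c]{dj}, \cite[\S7]{cd}). We go through it in order to check (B3).

\begin{lemma}\label{l:gromov}
For each $m\ge 1$ there is a cubical block over $\gs^m$.
\end{lemma}

\begin{proof}
For $m=1$ take an interval. Suppose $G$ is a cubical block over $\gs^m$. Let $S$ be the barycentric subdivision of $\bo\gs^{m+1}$, folded onto $\gs^m$ by sending the barycenter of a $j$-face to the $j$th vertex. A transposition of two vertices of $\gs^{m+1}$ induces a reflection $s$ of $S$ which preserves the folding. The two closed hemispheres $S_+$, $S_-$ which it interchanges are subcomplexes. Put
\begin{align*}
G'&=\bigl(G_S\times[0,4]\bigr)\big/\,(x,0)\sim(x,4)\text{ for }x\in G_{S_-},\\
\Omega&=\bigl(S\times[0,4]\bigr)\big/\,(x,0)\sim(x,4)\text{ for }x\in S_-.
\end{align*}
Identify the image of $G_{S_+}\times\{0,4\}$ with $G_S$ by $(x,0)\mapsto x$ and $(x,4)\mapsto s(x)$. Each proper face $\ga$ of $\gs^{m+1}$ is a subcomplex of $S$; let $G'_\ga$ be the corresponding subspace of $G_S$. The rest of $G'$ is the top stratum. Stratify $\Omega$ in the same way. Condition (B2) for $G'$ follows from Lemma~\ref{l:functor}~(2).

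The space $\Omega$ is $S^m\times S^1$ cut open along a hemisphere of $S^m\times\{\mathrm{pt}\}$. So it is homeomorphic to the connected sum $D^{m+1}\#(S^m\times S^1)$, and we have identified its boundary with $\bo\gs^{m+1}$. A collar shows that $\Omega$ satisfies (B1). The connected sum embeds in $D^{m+1}\times\rr$ as $D^{m+1}\times 0$ with a tube attached. A tubular neighborhood, vertical along the boundary, is an open embedding $\Omega\times\rr\to D^{m+1}\times \rr$. Identify $D^{m+1}$ with $\gs^{m+1}$ by coning the homeomorphism $\bo D^{m+1}=\bo\Omega\to\bo\gs^{m+1}$. The embedding is then strata-preserving, so $\Omega$ satisfies (B3).

The maps in Lemma~\ref{l:functor}~(1) and (3), for $L=S$, respect the hemispheres and commute with $s$. Their products with the identity of $[0,4]$ therefore descend to strata-preserving open embeddings of open subsets of $G'$ in $\Omega$, and to a strata-preserving local homeomorphism $G'\times\rr^q\to\Omega\times\rr^q$. Hence $G'$ satisfies (B1) and (B3).

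Divide $[0,4]$ into unit edges and fold it onto $I$, with $0$ and $4$ going to $0$. This makes $G'$ a cube complex over $I^{m+1}$. By Lemma~\ref{l:flag}, a vertex link in $G'$ is either a vertex link of $G_S\times[0,4]$, which is flag, or the union of two such along a subcomplex which is full in both. Such a union is flag. Finally we check ($*$). For a cube in the image of $G_S\times\{0,4\}$ it follows from ($*$) for $G_S$. Any other cube has, at each vertex, an edge whose interior lies in $G_S\times(0,4)$; both the edge and the cube are carried by $\gs^{m+1}$.
\end{proof}

\paragraph{The Charney--Davis block.}
We quote the following. Without the last sentence of (1) it is in \cite[\S6 and Proposition 7.1]{cd}. That sentence is due to Bustamante, Reyes and Riolo \cite[\S\S1.2--1.3]{brr}.

\begin{theorem}\label{t:cd}\textup{(\cite{cd}, \cite{brr}).}
For each $m\geq 1$ there is a compact hyperbolic $m$-manifold with corners $C$ with the following properties.
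\begin{enumerate}[\upshape (1)]
\item The faces of $C$ are totally geodesic, meet orthogonally, and form a poset isomorphic to the face poset of $I^m$. Every face is connected and $C$ is stably parallelizable.
\item If $L$ is a cube complex over $I^m$ with flag vertex links, then $C_L$ is a finite piecewise hyperbolic complex which is locally $\CAT(-1)$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{p:block}
For each $m\ge 1$ there is a block $X$ over $\gs^m$ such that, for every complex $L$ over $\gs^m$, the space $X_L$ is a finite piecewise hyperbolic, locally $\CAT(-1)$ complex.
\end{proposition}

\begin{proof}
First we show that $C$ is a block over $I^m$. Only (B3) needs proof. Choose smooth functions $p_i:C\to[0,1]$ such that $p_i$ and $1-p_i$ are defining functions for the $i$th pair of opposite facets. Choose a smooth embedding $j:C\to\rr^q$ with $q>m$. Then $e=(p_1,\dots,p_m,j)$ is a strata-preserving embedding of $C$ in $I^m\times\rr^q$. At a point $x$, the differentials $dp_i$ with $p_i(x)\in\{0,1\}$ are independent. So near $x$ the tangent bundle of $e(C)$ has a complement in $\rr^{m+q}$ on which the corresponding coordinates vanish. Complements form an affine space. A partition of unity therefore gives a complement $\nu$ over all of $C$ whose $i$th coordinate vanishes near the $i$th pair of facets, for each $i$. The bundle $\nu$ is stably trivial and has rank $q>m$, so it is trivial. On a small open disk bundle of $\nu$, the map $(x,u)\mapsto e(x)+u$ is a strata-preserving local diffeomorphism to $I^m\times\rr^q$. This proves (B3).

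Now let $G$ be a cubical block over $\gs^m$. Put $X=C_G$, with faces $X_\ga=C_{G_\ga}$. Composing the maps of Lemma~\ref{l:functor} with those given by (B1) and (B3) for $G$, we see that $X$ is a block over $\gs^m$. Since $X_L=C_{G_L}$, the proposition follows from Lemma~\ref{l:flag} and Theorem~\ref{t:cd}~(2).
\end{proof}

\section{Some facts about hyperbolized pairs}\label{s:pairs}
\paragraph{Removing a cone point.}
Recall that an adjunction space $A\cup_gN$ of compact ANRs is a compact ANR. In the special case $A=E$, $g=\id$, properties (I) and (II) in the next lemma are due to Davis--Januszkiewicz--Weinberger \cite{djw} and (III) is due to Belegradek \cite{bel}. We adapt their branched covering argument to an arbitrary $A$.

\begin{lemma}\label{l:cone}
Let $Z$ be a finite piecewise hyperbolic, locally $\CAT(-1)$ complex. Suppose an open neighborhood of a point $v$ is identified with an open cone $(E\times[0,2))/(E\times 0)$, where $E$ is a compact polyhedron and $v$ is the cone point. Let $H$ be the complement in $Z$ of the open cone of radius $1$, and identify $E$ with $E\times 1$. Then $(H,E)$ is hyperbolized.
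\end{lemma}

We allow $E=\emptyset$, in which case $v$ is isolated and $H=Z-v$.

\begin{proof}
Being a retract of $Z-v$, the space $H$ is an ANR. Subdivide $Z$ into hyperbolic simplices with $v$ as a vertex. Up to homotopy equivalence rel $A$, the space $A\cup_gH$ is the homotopy pushout of $Z-v$ and $A$ along a punctured cone neighborhood of $v$. Small cones on $E$ and small metric balls about $v$ can be nested alternately. Hence the inclusion of a punctured neighborhood of one kind in one of the other kind is a homotopy equivalence. So we may assume that $H$ is the complement of the open $\eps$-ball about $v$ and that $E$ is the $\eps$-sphere, where the closed $2\eps$-ball lies in the open star of $v$.

Let $Y$ be a component of $A\cup_gH$. If $Y\subset A$, there is nothing to prove. Otherwise let $\wt Y$ be its universal cover and put $\Gamma=\pi_1(Y)$. Let $\wt A$, $\wt H$, $\wt E$ be the pullbacks of $\wt Y$ to $A$, $H$, $E$, so that $\wt Y=\wt A\cup_{\wt E}\wt H$. Denote the components of $\wt A$ by $A_\gl$, and let $E_\gl$ be the part of $\wt E$ which maps to $A_\gl$. Attach to $\wt H$ a cone of radius $\eps$ on each $E_\gl$, with cone point $v_\gl$. Call the result $\wh Z$.

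Away from the $v_\gl$, the natural map $\wh Z\to Z$ is a covering of a union of components of $Z-v$. The triangulation lifts, so $\wh Z$ is a connected piecewise hyperbolic complex with finitely many shapes. The link of $v_\gl$ covers a union of components of the link of $v$; hence it is $\CAT(1)$. The other vertex links are links of $Z$. There is a map $\wt Y\to\wh Z$ which collapses each $A_\gl$ to $v_\gl$ and stretches a collar of $E_\gl$ over the cone. Since the $A_\gl$ are connected, each edge loop in $\wh Z$ is the image of a loop in $\wt Y$. Thus $\wh Z$ is simply connected, and it is $\CAT(-1)$ by \cite[Chapter II.5]{bh}. Let $\pi_\gl$ be the nearest point projection from $\wh Z$ to the closed $\eps$-ball about $v_\gl$. It does not increase distances, and it retracts the complement of the open ball onto $E_\gl$.

\emph{Proof of \textup{(II)}.} Fix $\gl$. Map $\wt H$ to $\wh Z$ by stretching the collars of the $E_\mu$ with $\mu\neq\gl$ over their cones, and follow this by $\pi_\gl$ and by $E_\gl\to A_\gl$. The composite is the attaching map on $E_\gl$ and is constant on every other $E_\mu$. So it extends to a retraction $\wt Y\to A_\gl$. Therefore each $A_\gl$ is simply connected, which is (II).

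\emph{Proof of \textup{(I)}.} Each $A_\gl$ is now the universal cover of an aspherical ANR, so it is contractible. Let $\mathcal C\subset\wh Z$ be the union of the closed cones. For $j\ge 2$, excision gives
\[
H_j(\wt Y)\cong H_j(\wt Y,\wt A)\cong H_j(\wt H,\wt E)\cong H_j(\wh Z,\mathcal C)=0 .
\]
By the Hurewicz Theorem, $Y$ is aspherical.

\emph{Proof of \textup{(III)}.} The group $\Gamma$ acts on the $1$-skeleton $\Theta$ of $\wh Z$ with finitely many orbits of edges, and freely away from the $v_\gl$. The orbits of the $v_\gl$ correspond to the components $A_j$ of $A\cap Y$, and their stabilizers are the conjugates of the $\pi_1(A_j)$. Since there are finitely many shapes, $\Theta$ is quasi-isometric to $\wh Z$ (see \cite[Chapter I.7]{bh}); so it is a hyperbolic graph. By \cite[Definition 2]{bow}, it remains to see that $\Theta$ is fine. By \cite[Proposition 2.1]{bow}, this means that for each vertex $x$, a ball of finite radius in the graph $\Theta-x$ contains only finitely many neighbors of $x$. Only the $v_\gl$ can have infinite valence. An edge path of bounded length in $\Theta-v_\gl$ between two neighbors of $v_\gl$ is taken by $\pi_\gl$ to a path of bounded length in $E_\gl$. The ends of the new path are the points where the two corresponding edges at $v_\gl$ cross $E_\gl$. As $E_\gl$ is a locally isometric covering of a compact space, only finitely many crossing points can be reached from a given one by paths of bounded length. So $\Theta$ is fine.
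\end{proof}

\paragraph{Gluing.}
The reason for allowing every $A$ and every $g$ in the definition is that the property can then be iterated.

\begin{lemma}\label{l:trans}
Suppose $(N,F)$ and $(H,E)$ are hyperbolized and that $E$ is embedded in $N$. Then $(N\cup_EH,F)$ is hyperbolized.
\end{lemma}

\begin{proof}
Given $g:F\to A$, put $A'=A\cup_gN$. This is a compact ANR with aspherical components, and $A\cup_g(N\cup_EH)=A'\cup_EH$. Properties (I) and (II) follow at once. Property (III) follows from a theorem of Dru\c tu and Sapir \cite[Corollary 1.14]{ds}: if a finitely generated group is hyperbolic relative to subgroups $\Gamma_i$, and each $\Gamma_i$ is hyperbolic relative to subgroups $\Gamma_{ij}$, then the group is hyperbolic relative to the $\Gamma_{ij}$.
\end{proof}

We also need to glue normal cobordisms.

\begin{lemma}\label{l:normal}
Suppose $B_1$ is normally cobordant to $B$, with normal map $f$. Let $P$ be a compact codimension $0$ submanifold of the interior of $B_1$ with bicollared boundary. Suppose $P'$ is normally cobordant to $P$, with normal map $h$. Then the manifold obtained from $B_1$ by replacing $P$ with $P'$ is normally cobordant to $B$. Its normal map is $f\circ h$ on $P'$ and is $f$ elsewhere.
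\end{lemma}

\begin{proof}
Let $r_W:W\to B$ and $r:V\to P$ be the given cobordisms and retractions. Then $W'=W\cup_PV$ is a manifold with the required boundary, and $r$ extends to a retraction $\bar r:W'\to W$. Put $\gt=\gt_{W'}$. By hypothesis there is a homotopy $k_t$ from $\gt\vert_V$ to $\gt\circ r$. Follow it by the reverse of $k_t\circ r$, which is a homotopy from $\gt\circ r$ to itself. Over $P$ the result is a homotopy followed by its reverse. By the homotopy extension property, $\gt\vert_V\simeq\gt\circ r$ rel $P$. Hence $\gt\simeq\gt\circ\bar r\simeq\gt_B\circ r_W\circ\bar r$, and $r_W\circ\bar r$ is the desired retraction.
\end{proof}

\section{Existence}\label{s:exist}
\paragraph{Hyperbolizing one piece.}
In the next proposition $P$ has two faces. In the application, $E$ is where $P$ meets the finished region and $D$ is where it meets the remainder. Either may be empty. The manifold $P'$ is the usual relative hyperbolization of $(P,\bo P)$ from \cite{djw} and \cite{bel}. What matters for us is that (2) and (3) hold simultaneously.

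\begin{proposition}\label{p:patch}
Let $P$ be a compact PL $n$-manifold, $n\ge 2$. Suppose $\bo P=D\cup E$, where $D$ and $E$ are compact PL $(n-1)$-submanifolds with $D\cap E=\bo D=\bo E$. Then there is a manifold $P'$ normally cobordant to $P$, with normal map $h$, which is a union $P'=H\cup T$ of two compact $n$-manifolds with the following properties.
\begin{enumerate}[\upshape (1)]
\item $H\cap\bo P=E$ and $T\cap\bo P=D$. The intersection $D'=H\cap T$ is an $(n-1)$-manifold with $\bo D'=\bo D$, and $\bo H=E\cup D'$, $\bo T=D\cup D'$.
\item $(H,E)$ is hyperbolized.
\item $h(T)\subset D$.
\item The inverse image under $h$ of each component of $P$ is connected.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K$ be the barycentric subdivision of a triangulation of $P$ in which $D$ and $E$ are subcomplexes, and let $K_D$, $K_E$ be the corresponding subcomplexes of $K$. The usual folding $K\to\gs^n$ extends to a folding of the cone $L=v*K$ onto $\gs^{n+1}=w*\gs^n$. Let $t\in[0,1]$ denote the cone coordinate on either cone, with $t=0$ at the apex. Thus $L-v=P\times(0,1]$.

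Let $X$ be the block over $\gs^{n+1}$ from Proposition~\ref{p:block}, and let $\psi$ be a chart at the point $X_w$. Its image contains $\{t\le 3\eps\}$ for some $\eps\in(0,1/3)$. The chart identifies a neighborhood of the point $X_v$ in $X_L$ with a neighborhood of $\{t\le 3\eps\}$ in $L$, preserving strata. Using this identification, put
\[
V=X_L-\{t<\eps\},
\]
and regard $P$ as the subspace $\{t=\eps\}$ of $V$. Define
\[
P'=V\cap X_{K\cup\, v*\bo K},\qquad H=V\cap X_{K\cup\, v*K_E},\qquad T=V\cap X_{v*K_D}.
\]
By Lemma~\ref{l:functor}~(1), the system $(V;P,P',H,T)$ is locally homeomorphic to the system one gets when the block is $\gs^{n+1}$ itself. In that case
\[
V=P\times[\eps,1],\qquad H=(P\times 1)\cup (E\times[\eps,1]),\qquad T=D\times[\eps,1].
\]
It follows that in general $V$ is a compact $(n+1)$-manifold with $\bo V=P\cup_{\bo P}P'$, that $P'$, $H$ and $T$ are $n$-manifolds, and that (1) holds. Statement (2) is Lemma~\ref{l:cone}, applied to $Z=X_{K\cup\, v*K_E}$ and the cone neighborhood $\{t<2\eps\}$ of $X_v$.

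Next we define the retraction. Let $\Phi:X\times\rr^q\to\gs^{n+1}\times\rr^q$ be as in (B3), and let $p_0:X\to\gs^{n+1}$ be the first coordinate of $\Phi\vert_{X\times 0}$. Interpolate linearly between $p_0$ and $\psi$, using a cutoff function supported in the domain of $\psi$, to get a map $p$ which equals $\psi$ on $\{t\le2\eps\}$. The strata of $\gs^{n+1}$ are convex. So $p$ is homotopic to $p_0$ through strata-preserving maps. The induced maps $X_L\to L$ all take $X_L-X_v$ into $L-v$. Let $r$ be the composite
\[
V\xrightarrow{\ p_L\ } L-v=P\times(0,1]\longrightarrow P .
\]
It is the identity on $P$. Since $\Phi$ induces a local homeomorphism
\[
(X_L-X_v)\times\rr^q\to P\times(0,1]\times\rr^q,
\]
we have $\gt_V\simeq\gt_P\circ r$. Thus $V$ is a normal cobordism, with normal map $h=r\vert_{P'}$. The map $p_L$ takes $T$ into $v*K_D-v=D\times(0,1]$, which proves (3).

For (4) we may assume that $P$ is connected. Then $P'$ is the union of the connected space $X_K$ and the sets $X_{v*c}-\{t<\eps\}$, where $c$ ranges over the $(n-1)$-simplices of $\bo K$. Such a set is a retract of a connected $n$-manifold minus a point, so it is connected. It meets $X_K$ in the nonempty set $X_c$.
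\end{proof}

\paragraph{Smoothing.}
The other ingredient is the existence theorem for smooth structures. It applies to noncompact manifolds with boundary, provided that the boundary also has dimension at least $5$.

\begin{theorem}\label{t:ks}\textup{(Kirby--Siebenmann \cite[Essay IV]{ks}).}
Let $O$ be a metrizable topological manifold of dimension $\ge 6$, possibly with boundary. If $\gt_O$ lifts to $BO$, in particular if it is null-homotopic, then $O$ admits a smooth structure.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Cover $B$ by compact sets $\Lambda_1,\dots,\Lambda_k$ such that each $\Lambda_i$ lies in an open set $U_i$ homeomorphic to $\rr^n$ or to a half-space. For $0\le i\le k$ we construct a connected manifold $B_i$ normally cobordant to $B$, with normal map $f_i$, and compact $n$-manifolds $N_i$, $R_i$ (possibly empty) such that
\begin{enumerate}[\upshape (a)]
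\item $B_i=N_i\cup R_i$, where $N_i\cap R_i=\bo R_i$ and $\bo N_i=\bo B\sqcup\bo R_i$;
\item $(N_i,\bo B)$ is hyperbolized;
\item $f_i(R_i)$ is disjoint from $\Lambda_1\cup\dots\cup\Lambda_i$.
\end{enumerate}
This suffices, since (c) forces $R_k=\emptyset$, and then $B'=B_k=N_k$ has the required properties.

To start, let $B_0=B$ and $f_0=\id$. Let $N_0$ be a closed collar of $\bo B$, contained in a larger collar, and let $R_0$ be the closure of its complement. Condition (b) holds because $A\cup_gN_0$ deformation retracts onto $A$.

Suppose $B_i$ has been constructed, with $i<k$. Consider
\[
O=R_i\cap f_i^{-1}(U_{i+1}).
\]
This is an open subset of $R_i$, so it is an $n$-manifold with boundary $O\cap\bo R_i$. The map $\gt_O\simeq\gt_B\circ f_i\vert_O$ factors through the contractible space $U_{i+1}$. By Theorem~\ref{t:ks}, $O$ has a smooth structure. Choose one. No compatibility with earlier choices is required.

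Let $\rho:O\to[0,1]$ be a smooth function with compact support which equals $1$ on the compact set $R_i\cap f_i^{-1}(\Lambda_{i+1})$. Extend it by $0$ to $R_i$. Let $a\in(0,1)$ be a regular value of both $\rho\vert_O$ and $\rho\vert_{\bo O}$, and put
\begin{gather*}
P=\{\rho\ge a\},\qquad Q=\{\rho\le a\},\qquad D=\{\rho=a\},\\
E=P\cap\bo R_i,\qquad E^*=Q\cap\bo R_i .
\end{gather*}
Then $P$ is a compact smooth manifold with corners, with faces $D$ and $E$. A smooth triangulation makes it a PL manifold as in Proposition~\ref{p:patch}. The set $Q$ is a compact topological manifold with boundary $D\cup E^*$. By (c) and the choice of $\rho$,
\begin{equation}\label{e:miss}
f_i(Q)\cap(\Lambda_1\cup\dots\cup\Lambda_{i+1})=\emptyset .
\end{equation}
The closure of the complement of $P$ in $B_i$ is $N_i\cup_{E^*}Q$, which is a manifold with boundary $\bo B\sqcup\bo P$. Hence $\bo P$ is bicollared in $B_i$.

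Let $P'=H\cup T$ and $h$ be given by Proposition~\ref{p:patch}. Define $B_{i+1}$ by replacing $P$ with $P'$. It is connected by Proposition~\ref{p:patch}~(4). By Lemma~\ref{l:normal} it is normally cobordant to $B$, with normal map $f_{i+1}$ equal to $f_i\circ h$ on $P'$ and to $f_i$ elsewhere. Put
\[
N_{i+1}=N_i\cup_EH,\qquad R_{i+1}=Q\cup_DT .
\]
By Proposition~\ref{p:patch}~(1), each of these is the union of two manifolds along a codimension $0$ submanifold of their boundaries whose own boundary is bicollared there. So both are manifolds. They meet in the closed manifold $E^*\cup D'$, and
\[
\bo R_{i+1}=E^*\cup D',\qquad \bo N_{i+1}=\bo B\sqcup(E^*\cup D').
\]
This is (a). Condition (b) follows from Proposition~\ref{p:patch}~(2) and Lemma~\ref{l:trans}. Finally, $h(T)\subset D\subset Q$ by Proposition~\ref{p:patch}~(3). Therefore $f_{i+1}(R_{i+1})=f_i(Q)$, and (c) follows from \eqref{e:miss}.
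\end{proof}

\begin{remark}\label{r:nonstrict}
Theorem~\ref{t:cd} is needed only for property (III). If the block $X$ is replaced throughout by the cubical block $G$ of Lemma~\ref{l:gromov}, then the complexes $G_L$ are locally $\CAT(0)$ by Lemma~\ref{l:flag}, and the proofs of (I) and (II) are unchanged. So the assertions about asphericity and $\pi_1$-injectivity do not depend on \cite{cd} or \cite{brr}.
\end{remark}

\section{Cobordism and the reflection group trick}\label{s:apps}
\paragraph{Aspherical boundaries.}
Here we take $A$ to be the boundary itself.

\begin{proof}[Proof of Corollary~\ref{c:bound}]
Let $M=\bo B$, with $B$ oriented if $M$ is an oriented boundary. When $d\le 3$ we can take $B$ to be PL: manifolds of dimension $\le 3$ are PL, and every closed $3$-manifold bounds a smooth $4$-manifold, which can be oriented if the $3$-manifold is. After taking connected sums, we may assume $B$ is connected. For $d\ge 5$ apply Theorem~\ref{t:main}. For $d\le 3$ apply Proposition~\ref{p:patch} with $P=B$ and $D=\emptyset$, so that $P'=H$. In either case we get a connected manifold $B'$, normally cobordant to $B$, with $(B',M)$ hyperbolized. Take $A=M$ and $g=\id$. Then $A\cup_gB'=B'$, and (I), (II), (III) are the desired conclusions. An orientation of $B$ pulls back to an orientation of $B'$ which induces the same orientation on $M$.
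\end{proof}

In particular, two closed aspherical manifolds of dimension $\ge5$ which are topologically cobordant are joined by an aspherical cobordism in which both are $\pi_1$-injective.

\paragraph{Closed manifolds.}
Corollary~\ref{c:closed} is the case $\bo B=A=\emptyset$ of Theorem~\ref{t:main}. Since the normal map has degree one and pulls back the stable tangent microbundle, it preserves every characteristic number, including those which involve the Kirby--Siebenmann class $\Delta\in H^4(M;\zz/2)$.

\begin{example}\label{ex:gs}
Galewski and Stern \cite{gs} constructed a closed $5$-manifold $M^5$ with $\Sq^1\Delta\neq0$. By their work and Manolescu's \cite{man}, no closed manifold with $\Sq^1\Delta\ne0$ can be triangulated (cf.~\cite[\S1]{dfl}). For $k\ge1$, the characteristic number $(\Sq^1\Delta)\,w_{2k}$ of $M^5\times\rr P^{2k}$ is nonzero. So the cobordism class of this product contains no triangulable manifold. By Corollary~\ref{c:closed} it contains an aspherical manifold with word hyperbolic fundamental group, as does every other class in its dimension.
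\end{example}

\paragraph{Closing up a manifold with boundary.}
The reflection group trick uses the cells dual to a triangulation of $\bo A$ as mirrors. Theorem~\ref{t:main} lets us dispense with mirrors.

\begin{proof}[Proof of Corollary~\ref{c:reflect}]
We may assume $\bo A\neq\emptyset$. Apply Theorem~\ref{t:main} to $B=A$, and let $g:\bo B'=\bo A\to A$ be the inclusion. Then $A\cup_gB'$ is a closed, connected manifold. By (I) and (III) it is aspherical and its fundamental group is hyperbolic relative to $\pi_1(A)$. The identity of $A$ and the normal map $B'\to A$ fit together to give a retraction onto $A$.
\end{proof}

\section{Dimensions four and five}\label{s:low}
\paragraph{Closed manifolds of low dimension.}
In these dimensions the failure to be PL can usually be confined to a submanifold which is already aspherical. This is how Davis and Januszkiewicz \cite[\S5]{dj} treated the $E_8$-manifold (see also \cite{brr}). The next proposition is a variation on their argument, included to show which case of Corollary~\ref{c:closed} is left.

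\begin{proposition}\label{p:low}
Let $M$ be a closed, connected topological $n$-manifold, $2\le n\le5$. If $n=5$, suppose $w_1\Delta=0$ in $H^5(M;\zz/2)$. Then some closed aspherical manifold with word hyperbolic fundamental group is normally cobordant to $M$.
\end{proposition}

\begin{proof}
It is enough to find a connected manifold normally cobordant to $M$ which is a union $A\cup P$ of two manifolds along their common boundary, where $P$ is PL and $A$ is empty, contractible, or homotopy equivalent to $S^1$. Indeed, apply Proposition~\ref{p:patch} to $P$ with $D=\emptyset$. By Lemma~\ref{l:normal}, $A\cup P'$ is normally cobordant to $M$. It is aspherical, and its fundamental group is hyperbolic relative to a cyclic group, hence word hyperbolic. For $n\le3$, take $A=\emptyset$.

Let $A_0$ be the contractible $4$-manifold bounded by the Poincar\'e homology sphere $\Sigma$, and let $M_{E_8}$ be its union with the $E_8$ plumbing \cite{freedman}. The Kirby--Siebenmann invariants of $M_{E_8}$ and of $A_0$ rel boundary are nonzero.

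Suppose $n=4$. For each $l$, the sum $M\#\,l(S^2\times S^2)$ is normally cobordant to $M$, by the boundary connected sum of $M\times I$ with $l$ copies of $S^2\times D^3$. A closed connected $4$-manifold with $\Delta=0$ becomes smoothable after adding enough copies of $S^2\times S^2$ \cite[\S8.6]{fq}. So if $\Delta(M)=0$ we can take $A=\emptyset$. Otherwise $M\# M_{E_8}\#\,l(S^2\times S^2)$ is smoothable for some $l$. Its connected sum with $-M_{E_8}$ is the union of $A_0$ and a smooth manifold. By Freedman's classification $M_{E_8}\#-M_{E_8}\cong\#\,8(S^2\times S^2)$, so this connected sum is $M\#\,(l+8)(S^2\times S^2)$.

Suppose $n=5$. The Poincar\'e dual of $\Delta$ is the class of a loop $\gamma$, which preserves orientation since $w_1\Delta=0$. The manifold $M$ has a handle decomposition \cite[\S9.1]{fq}. The interior of the union of the $0$- and $1$-handles is smoothable and carries $\pi_1(M)$. So we can take $\gamma$ to be embedded, with a neighborhood $\rr^4\times S^1$. The double of $A_0$ is $S^4$, so $A_0$ embeds in $\rr^4$ with bicollared boundary. Put $A=A_0\times S^1$, let $P$ be the closure of its complement, and give $\Sigma\times S^1$ the product PL structure. By duality, the obstructions to extending this structure over $A$ and over $P$ lie in $H_1(A;\zz/2)$ and $H_1(P;\zz/2)$. Their images in $H_1(M;\zz/2)$ add up to $[\gamma]$, and the first image is $[\gamma]$. With $\zz/2$ coefficients, $H_2(M,P)\cong H^3(A)=0$, so $H_1(P)\to H_1(M)$ is injective. Hence the second obstruction vanishes, and $P$ is PL by \cite{ks}.
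\end{proof}

Together with Corollary~\ref{c:closed}, this covers all closed, connected, orientable topological manifolds of dimension $\ge 2$.

\paragraph{The $4$-dimensional face.}
The hypothesis $n\ge6$ was used once in the proof of Theorem~\ref{t:main}, to smooth $O$ together with its boundary. For $n=5$ the face $E\subset\bo O$ is $4$-dimensional. At the last stage it is the whole closed $4$-manifold $\bo R_{k-1}$, and Theorem~\ref{t:ks} does not apply. So our argument leaves the following open.

\begin{question}
Does Theorem~\ref{t:main} hold for $n=5$?
\end{question}

A positive answer would remove the restriction $d\ne4$ from Corollary~\ref{c:bound}. (Only nonsmoothable $4$-manifolds are at issue there, since a smooth $4$-manifold which bounds topologically also bounds smoothly.) It would also settle another problem from \cite{dfl}. By Wu's formula, $w_1\Delta=\Sq^1\Delta$ on a closed $5$-manifold. So hyperbolizing the Galewski--Stern manifold would produce a closed aspherical $5$-manifold which cannot be triangulated.

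\end{document}
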